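\documentclass[reqno]{amsart}

\usepackage{amssymb,mathtools,hyperref,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Class field towers]{Infinite $\ell$-class field towers of uniformly bounded root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}We prove that for every prime $\ell$, some number field of root discriminant less than $1059$ has an infinite $\ell$-class field tower. The field can be taken to have degree $O(\ell(\log\ell)^3)$. With no restriction on the degree, a single field serves any finite set of primes. The construction starts from a CM field of large degree and ramifies only a small fraction of the primes above one rational prime. For infinitely many $\ell$, we also obtain totally real examples of bounded root discriminant, as well as Galois examples that are tamely ramified within a fixed set of four primes.\end{abstract}

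\maketitle

\section{Introduction}\label{sec:1}

The root discriminant of a number field $K$ with discriminant $D$ is $\rd(K)=|D|^{1/[K:\bQ]}$. It does not change in unramified extensions, so it is constant along the $\ell$-class field tower of $K$, whose union is the maximal unramified pro-$\ell$ extension of $K$. For a prime $\ell$, set
$$\alpha_\ell=\inf\{\rd(K)\mid\text{the $\ell$-class field tower of $K$ is infinite}\}.$$
The purpose of this paper is to decide whether $\alpha_\ell$ stays bounded as $\ell$ grows.

Each $\alpha_\ell$ is finite by the theorem of Golod and Shafarevich \cite{GS}, and each exceeds $22.3$ by the analytic discriminant bounds surveyed in \cite{Odl}. Most work on upper bounds concerns $2$-towers; see \cite{Mar,HM,HMR21}. For $\ell=3$ see \cite{Les}, for $\ell=3,5,7$ see \cite{LX}, and for constructions that apply to every $\ell$ see \cite{Bru,Scho,HMR20}. We know of no earlier upper bound on $\alpha_\ell$ that is independent of $\ell$. Ours rests on the following example for $\ell=2$, which is verified in the appendix.

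\begin{theorem}[Martinet \cite{Mar}]\label{thm:martinet}There is a totally real number field of root discriminant $4\sqrt{70035}=1058.56\ldots$ whose $2$-class field tower is infinite.\end{theorem}

There is a natural reason to expect $\alpha_\ell$ to grow. The standard way to produce a class group of large $\ell$-rank is to take a cyclic extension of degree $\ell$ of some field $M$ and apply genus theory. This yields nothing until the number of ramified primes passes the unit rank of $M$, which is at least $[M:\bQ]/2-1$. Every tamely ramified prime has norm greater than $\ell$, so by then the root discriminant has been multiplied by roughly $\sqrt{\ell}$ or more. Nevertheless, $\alpha_\ell$ is bounded.

\begin{notation}We write $\beta=4\sqrt{70035}$. For a finitely generated abelian group $A$, we write $\rk_\ell A$ for the dimension of $A\otimes\bF_\ell$. An extension called unramified without qualification is also unramified at the infinite places.\end{notation}

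\begin{theorem}\label{thm:main}For every $\varepsilon>0$ there is a constant $c(\varepsilon)$ with the following property. For every prime $\ell$, there is a number field $K$ with an infinite $\ell$-class field tower such that
$$\rd(K)\leq e^{\varepsilon}\beta\qquad\text{and}\qquad[K:\bQ]\leq c(\varepsilon)\,\ell(\log\ell)^3.$$
In particular, $\alpha_\ell\leq\beta<1059$ for all $\ell$.\end{theorem}

The content of the theorem is its uniformity. It is not meant to give the best constant for a particular small prime; Martinet already showed that $\alpha_2<92.4$. Because $\varepsilon$ is arbitrary, different primes can also be treated at once.

\begin{corollary}\label{cor:chain}There are number fields $K_1\subseteq K_2\subseteq\cdots$, all of root discriminant less than $1059$, such that the $\ell$-class field tower of $K_j$ is infinite for each of the first $j$ primes $\ell$.\end{corollary}

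The same construction gives $\ell$-ranks that, for fixed $\ell$, are within a logarithmic factor of the degree.

\begin{theorem}\label{thm:rank}There is an absolute constant $c>0$ with the following property. Let $0<\varepsilon\leq1$, let $\ell$ be an odd prime, and let $n\geq8$ be a power of $2$. Then there is a number field $K$ of degree $2n$ or $2\ell n$ such that
$$\rd(K)\leq e^\varepsilon\beta\qquad\text{and}\qquad\rk_\ell\Cl(K)\geq\frac{c\,\varepsilon n}{\log\ell\,\log n}-3.$$\end{theorem}

These results are proved in Section \ref{sec:2}. The starting point is that in a CM field of degree $2n$, the units have almost no effect on the minus part of a ray class group. Each pair of conjugate ramified primes therefore supplies a generator of the Galois group, and $O(\sqrt n)$ pairs are enough for the Golod--Shafarevich inequality. High in Martinet's tower, we find that many primes of norm $1\bmod\ell$ whose norms have product $e^{o(n)}$. Ramifying them barely changes the root discriminant.

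The use of minus parts to remove units from genus theory is classical in Iwasawa theory; see for instance \cite{Kid}. Applying genus theory over a large unramified extension of the base field is a device of Schoof \cite{Scho}. Adding ramification at high levels of a tower, where it costs little, is how Hajir, Maire, and Ramakrishna obtain infinitely ramified towers of bounded root discriminant \cite{HMR21}.

For odd $\ell$, the fields in Theorem~\ref{thm:main} are totally complex, and they involve an auxiliary prime that depends on $\ell$. Section \ref{sec:3} removes each of these features for infinitely many $\ell$. Both arguments rely on Labute's theory of mild pro-$p$ groups \cite{Lab}.

\begin{theorem}\label{thm:fixed}For infinitely many primes $\ell$, there is a finite Galois extension of $\bQ$ that has an infinite $\ell$-class field tower, is tamely ramified, and is unramified at all finite primes outside $\{7,19,61,163\}$.\end{theorem}

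\begin{theorem}\label{thm:real}There is a constant $C$ such that for infinitely many primes $\ell$, some totally real field of root discriminant at most $C$ has an infinite $\ell$-class field tower.\end{theorem}

We have not been able to prove Theorem~\ref{thm:real} for all $\ell$. The appendix collects what is needed about the towers over which the constructions take place.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rank}}\label{sec:2}

\begin{notation}For a pro-$p$ group $G$, let $d(G)$ and $r(G)$ be the minimal numbers of generators and relations. For a number field $M$, let $u(M)$ be the number of infinite places. If $\Sigma$ is a finite set of prime ideals of $M$, then $\Cl_\Sigma(M)$ is the ray class group modulo $\prod_{\fp\in\Sigma}\fp$, and $\Nm(\Sigma)=\prod_{\fp\in\Sigma}\Nm(\fp)$.\end{notation}

We use two standard facts. The first is the exact sequence
\begin{equation}\label{eq:ray}\cO_M^*\otimes\bZ_\ell\longrightarrow\bigoplus_{\fp\in\Sigma}(\cO_M/\fp)^*\otimes\bZ_\ell\longrightarrow\Cl_\Sigma(M)\otimes\bZ_\ell.\end{equation}
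The second is due to Shafarevich \cite{Sha}; see also \cite[Chapter 11]{Koch}. Suppose every prime in $\Sigma$ has norm $1\bmod\ell$, and let $G_\Sigma$ be the Galois group of the maximal pro-$\ell$ extension of $M$ unramified outside $\Sigma$. Then
\begin{equation}\label{eq:sha}d(G_\Sigma)=\rk_\ell\Cl_\Sigma(M)\qquad\text{and}\qquad r(G_\Sigma)\leq d(G_\Sigma)+u(M).\end{equation}
Note also that if $K$ has an infinite $\ell$-class field tower, then so does every finite extension of $K$.

Our first lemma is a familiar form of the Golod--Shafarevich criterion; compare \cite{HM,HMR21}.

\begin{lemma}\label{lem:tame}Let $\ell$ be an odd prime, and let $\Sigma$ be a finite set of primes of $M$ with norms $1\bmod\ell$. Let $M^\Sigma$ be the maximal pro-$\ell$ extension of $M$ that is unramified outside $\Sigma$ and has all ramification indices dividing $\ell$.
\begin{enumerate}[label=\textup{(\alph*)}]
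\item Every finite subextension $K$ of $M^\Sigma/M$ has $\rd(K)\leq\rd(M)\Nm(\Sigma)^{1/[M:\bQ]}$.
\item There is a finite subextension $K$ such that $M^\Sigma/K$ is unramified.
\item If $\rk_\ell\Cl_\Sigma(M)\geq2+2\sqrt{u(M)+|\Sigma|+1}$, then $M^\Sigma/M$ is infinite.
\end{enumerate}\end{lemma}

\begin{proof}All ramification is tame, so the relative discriminant of $K/M$ divides $\prod_{\fp\in\Sigma}\fp^{[K:M]}$. This gives (a).

Let $G=\Gal(M^\Sigma/M)$. Its nontrivial inertia groups are finite and lie in finitely many conjugacy classes. Some open normal subgroup therefore meets all of them trivially, which gives (b).

The inertia groups of $G_\Sigma$ are procyclic. So $G$ is obtained from $G_\Sigma$ by adding one relation for each $\fp\in\Sigma$, namely the $\ell^{\text{th}}$ power of a generator of an inertia group above $\fp$. These relations lie in the Frattini subgroup. By (\ref{eq:sha}), $d=d(G)$ equals $\rk_\ell\Cl_\Sigma(M)$, and $r(G)\leq d+u(M)+|\Sigma|$. The hypothesis of (c) implies $d\geq4$ and $r(G)\leq d^2/4$. Hence $G$ is infinite by the Golod--Shafarevich theorem (see Lemma~\ref{lem:exponent}).\end{proof}

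Next we specialize to CM fields. What matters below is that the required number of primes has order $\sqrt n$ rather than $n$.

\begin{proposition}\label{prop:cm}Let $F$ be a totally real field of degree $n$, let $E$ be a totally imaginary quadratic extension of $F$, and let $\ell$ be an odd prime. Let $T$ be a set of $t$ primes of $F$ that split in $E$ and have norms $1\bmod\ell$. Then there is a cyclic extension $K/E$ of degree $1$ or $\ell$, ramified only above $T$, such that
$$\rd(K)\leq\rd(E)\Nm(T)^{1/n}\qquad\text{and}\qquad\rk_\ell\Cl(K)\geq\frac t2-2.$$
If $t\geq44+4\sqrt n$, then the $\ell$-class field tower of this field $K$ is infinite.\end{proposition}

\begin{proof}For $W\subseteq T$, let $\Sigma(W)$ be the set of $2|W|$ primes of $E$ above $W$. Let $X(W)$ be the space of homomorphisms $\Cl_{\Sigma(W)}(E)\to\bF_\ell$ on which complex conjugation acts as $-1$. We regard these as characters of the absolute Galois group of $E$. Since $\ell$ is odd, (\ref{eq:ray}) stays exact on minus parts. The group $\cO_F^*$ has finite index in $\cO_E^*$, so the minus part of $\cO_E^*\otimes\bZ_\ell$ consists of roots of unity and is cyclic. The minus part of the middle term is a sum of $|W|$ nontrivial cyclic $\ell$-groups. The $\ell$-rank of a finite abelian group is at least that of any subgroup, so
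\begin{equation}\label{eq:minus}\dim X(W)\geq|W|-1.\end{equation}

We claim that there is a character $\chi\in X(T)$, ramified at exactly the primes in $\Sigma(W)$ for some $W\subseteq T$, such that
\begin{equation}\label{eq:half}\dim X(W)\geq\frac t2-1.\end{equation}
If $\dim X(\emptyset)\geq t/2-1$, take $\chi=0$ and $W=\emptyset$. Otherwise, (\ref{eq:minus}) shows that $X(T)/X(\emptyset)$ has dimension greater than $t/2$. Choose one prime of $E$ above each member of $T$, together with a generator of its tame inertia group. A character in $X(T)$ is ramified at a prime if and only if it is ramified at the conjugate prime. So evaluation at the chosen generators embeds $X(T)/X(\emptyset)$ in $\bF_\ell^t$. A subspace of dimension $m$ contains a vector with at least $m$ nonzero coordinates, for example the sum of a basis in reduced echelon form. This gives a character $\chi$ with $|W|>t/2$, and (\ref{eq:half}) follows from (\ref{eq:minus}).

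Let $K$ be the extension of $E$ cut out by $\chi$, and put $\Sigma=\Sigma(W)$. Then $K\subseteq E^\Sigma$ and $\Nm(\Sigma)\leq\Nm(T)^2$, so Lemma~\ref{lem:tame}(a) gives the bound on $\rd(K)$. Every prime of $\Sigma$ already has ramification index $\ell$ in $K$, so $E^\Sigma/K$ is unramified. In particular, the characters in $X(W)$ become unramified over $K$. Only the multiples of $\chi$ become trivial, so $\rk_\ell\Cl(K)\geq\dim X(W)-1\geq t/2-2$.

Finally, suppose $t\geq44+4\sqrt n$. Then $t(t-44)\geq16n$, which implies $(t-6)^2\geq16(n+2t+1)$. As $u(E)=n$ and $|\Sigma|\leq2t$, we obtain
$$\rk_\ell\Cl_\Sigma(E)\geq\frac t2-1\geq2+2\sqrt{u(E)+|\Sigma|+1}.$$
By Lemma~\ref{lem:tame}(c), $E^\Sigma$ is an infinite unramified pro-$\ell$ extension of $K$.\end{proof}

It remains to find enough primes $T$ of small norm. We take them all above one rational prime, in a field where residue degrees are forced to be small.

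\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rank}]Let $F_0=\bQ(\sqrt2,\sqrt{29},\sqrt{2415})$ and $E_0=F_0(\sqrt{-1})$. By Lemma~\ref{lem:martinet}, both have root discriminant $\beta$, and $F_0$ settles Theorem~\ref{thm:main} for $\ell=2$. From now on let $\ell$ be odd and $\varepsilon\leq1$.

Let $n\geq8$ be a power of $2$. Lemmas~\ref{lem:exponent} and \ref{lem:martinet} provide an unramified Galois extension $F/F_0$ of degree $n/8$ whose Galois group has exponent at most
$$f=2\log_2n.$$
The field $F$ is totally real of degree $n$. The CM field $E=F(\sqrt{-1})$ is unramified over $E_0$, so $\rd(E)=\beta$.

Let $q$ be the least prime congruent to $1$ modulo $8\cdot70035\cdot\ell$. By Linnik's theorem \cite{Lin}, $\log q\leq c_0\log\ell$ for an absolute constant $c_0$. The field $E_0$ is abelian of conductor $8\cdot70035$, so $q$ splits completely in $E_0$. Each prime of $F$ above $q$ therefore splits in $E$ and has residue degree at most $f$. There are at least $n/f$ such primes, and their norms are $1\bmod\ell$. Let $T$ consist of
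$$t=\left\lfloor\frac{\varepsilon n}{f\log q}\right\rfloor$$
of them. Then $\Nm(T)\leq q^{ft}\leq e^{\varepsilon n}$. Proposition~\ref{prop:cm} produces a field $K\supseteq E_0$ of degree $2n$ or $2\ell n$ with $\rd(K)\leq e^\varepsilon\beta$ and
$$\rk_\ell\Cl(K)\geq\frac t2-2\geq\frac{\varepsilon n}{4c_0\log\ell\,\log_2n}-3.$$
This proves Theorem~\ref{thm:rank}.

The $\ell$-class field tower of $K$ is infinite once $t\geq44+4\sqrt n$. For this it is enough that $\varepsilon n/(f\log q)\geq49\sqrt n$, and hence enough that
$$\frac{\sqrt n}{\log_2n}\geq\frac{98c_0}{\varepsilon}\log\ell.$$
The left side is bounded below by a constant multiple of $n^{1/3}$. So the inequality holds for some power of $2$ with $n=O(\varepsilon^{-3}(\log\ell)^3)$. Since $[K:\bQ]\leq2\ell n$, Theorem~\ref{thm:main} follows.\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chain}]Fix $0<\varepsilon\leq 1$ with $e^\varepsilon\beta<1059$, and let $L_1=E_0$. For $i\geq2$, let $L_i\supseteq E_0$ be the field just constructed for the $i^{\text{th}}$ prime, with $2^{-i}\varepsilon$ in place of $\varepsilon$. Put $K_j=L_1\cdots L_j$. This field inherits the infinite towers of $L_1,\dots,L_j$. The different of $K_j/E_0$ divides the product of the differents of the $L_i/E_0$, so
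$$\frac{\rd(K_j)}{\beta}\leq\prod_{i=1}^j\frac{\rd(L_i)}{\beta}\leq e^\varepsilon.\qedhere$$\end{proof}

\section{Fixed ramification and totally real fields}\label{sec:3}

In Section \ref{sec:2}, the norms in $T$ were made congruent to $1\bmod\ell$ by choosing $q$ after $\ell$. If $q$ is instead fixed, the congruence must come from the residue degrees. We will work inside pro-$3$ extensions of $\bQ$, so the relevant primes $\ell$ are those modulo which $q$ has order $3^k$. By Zsigmondy's theorem, there is such a prime $\ell$ for every $k\geq1$. It satisfies $\ell\equiv1\bmod3^k$.

\begin{proof}[Proof of Theorem \ref{thm:fixed}]Let $S=\{7,19,61,163\}$, and let $\Omega$ be the maximal pro-$3$ extension of $\bQ$ unramified outside $S$. It is totally real and tamely ramified. Its Galois group $G$ has $d(G)=r(G)=4$, and Labute proves that $G$ has cohomological dimension $2$ \cite{Lab}. Thus $G$ is torsion-free. The inertia groups at $7$ are nontrivial because $\Omega$ contains the cubic field of conductor $7$, so they are infinite. In a tame Galois extension of $\bQ$, the ramification index $e$ and residue degree $f$ of $7$ satisfy $e\mid7^f-1$. Hence the residue degree of $7$ is unbounded in $\Omega$.

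Let $\ell$ be a prime modulo which $7$ has order $3^k$, where $k\geq1$. Choose a finite Galois extension $F_1/\bQ$ in $\Omega$ in which the residue degree of $7$ is divisible by $3^k$. Composing $F_1$ with the fields from Lemma~\ref{lem:exponent} gives Galois extensions $F/\bQ$ in $\Omega$, of arbitrarily large degree $n$, whose Galois groups have exponent $O(\log n)$. Both $e$ and $f$ are orders of cyclic subquotients of $\Gal(F/\bQ)$. So the number of primes of $F$ above $7$ is at least a constant multiple of $n/(\log n)^2$, which exceeds $44+4\sqrt n$ for large $n$.

These primes have norms $1\bmod\ell$, and they split in $E=F(\sqrt{-19})$ because $-19\equiv3^2\bmod7$. Proposition~\ref{prop:cm} gives a tame extension $K/E$, ramified only above $7$, with an infinite $\ell$-class field tower. The normal closure of $K/\bQ$ has the required properties.\end{proof}

Over a totally real field, the units cannot be avoided by passing to an eigenspace. We will instead offset them exactly with the primes above a single fixed rational prime. This requires all of those primes to have the same Frobenius element in a cyclic extension of large degree, which is arranged in Lemma~\ref{lem:central}.

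\begin{proof}[Proof of Theorem \ref{thm:real}]Let $S$, $G$, $q$, $g$, $N$, and $\kappa$ be as in Lemma~\ref{lem:central}, and let $\ell$ be a prime modulo which $q$ has order $3^k$, where $k\geq1$. We show that $C=2q\prod_{p\in S}p$ works.

The formula $\omega(x)=q^{\kappa(x)}$ defines a character $N\to\bF_\ell^*$ of order $3^k$. It extends to a character of the same order on some open normal subgroup $H\supseteq N$ of $G$, because $H^1(N,\bZ/3^k\bZ)$ is the direct limit of the groups $H^1(H,\bZ/3^k\bZ)$. Let $F_1$ be the fixed field of $H$, and let $M_1/F_1$ be the extension cut out by $\omega$. Fix a prime $q'\equiv1\bmod\ell$, outside $S\cup\{q\}$, that splits completely in $M_1$.

Apply Lemma~\ref{lem:exponent} to $G/N$ and compose the resulting fields with $F_1$. This gives Galois extensions $F/\bQ$ containing $F_1$ and fixed by $N$, of arbitrarily large degree $n$, whose Galois groups have exponent $O(\log n)$. Put $M=FM_1$, a totally real field. The prime $q$ splits completely in $F$. A Frobenius element at any of the $n$ primes above it is a conjugate of $g$, and so is sent to $q$ by $\omega$. Therefore $\Delta=\Gal(M/F)$ is cyclic of order $3^k$, and these $n$ primes are inert in $M$.

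The primes of $F$ above $q'$ split completely in $M$ and have residue degree $O(\log n)$. For large $n$ we may thus choose a set $T$ of $t=\lceil n^{2/3}\rceil$ of them, and $\Nm(T)^{1/n}\leq2$. Let $\Sigma$ consist of the primes of $M$ above $q$ or $T$. They all have norms $1\bmod\ell$, and $|\Sigma|=n+3^kt$.

Lift $\omega$ to a character $\Delta\to\bZ_\ell^*$ and take $\omega$-eigenspaces in (\ref{eq:ray}). This preserves exactness since $\ell\neq3$. By Dirichlet's theorem, $(\cO_M^*\otimes\bQ)\oplus\bQ\simeq\bQ[\Delta]^n$, so the eigenspace on the left is free of rank $n$ over $\bZ_\ell$. In the middle term, each prime of $F$ above $q$ contributes a nontrivial cyclic group to the eigenspace, because its Frobenius element acts on the residue field of $M$ by $q^{\text{th}}$ powers. Each member of $T$ also contributes one, because $\Delta$ permutes the primes above it simply transitively. Hence
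$$\rk_\ell\Cl_\Sigma(M)\geq(n+t)-n=t.$$
For large $n$, this exceeds $2+2\sqrt{3^kn+n+3^kt+1}$. By Lemma~\ref{lem:tame}, some finite subextension $K$ of $M^\Sigma/M$ has an infinite $\ell$-class field tower. It is totally real because $\ell$ is odd. Since $M/\bQ$ is tame and unramified outside $S$,
$$\rd(K)\leq\rd(M)\Nm(\Sigma)^{1/(3^kn)}=\rd(M)\,q\Nm(T)^{1/n}\leq2q\prod_{p\in S}p.\qedhere$$\end{proof}

\section{Appendix: The base towers}\label{sec:4}

This section proves the three lemmas on pro-$2$ and pro-$3$ extensions that were used above.

\subsection{Quotients of small exponent} The proof of the Golod--Shafarevich theorem gives exponential growth as well as infinitude. We record the consequence that controls residue degrees.

\begin{lemma}\label{lem:exponent}Let $G$ be a finitely generated pro-$p$ group with $d(G)\geq4$ and $r(G)\leq d(G)^2/4$. For every power $m$ of $p$, the group $G$ has a quotient of order $m$ and exponent at most $p(\log_2m+2)$.\end{lemma}

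\begin{proof}Write $d=d(G)$ and $r=r(G)$. Let $I$ be the augmentation ideal of $\Lambda=\bF_p[[G]]$, and let $a_j=\dim\Lambda/I^j$. For $j\geq2$, a minimal presentation of $G$ gives the usual exact sequence \cite[Chapter 7]{Koch}
$$(\Lambda/I^{j-2})^r\longrightarrow(\Lambda/I^{j-1})^d\longrightarrow I/I^j\longrightarrow0.$$
Thus $a_j\geq da_{j-1}-ra_{j-2}+1$. The numbers $b_j=a_j-\frac d2a_{j-1}$ then satisfy $b_1=1$ and $b_j\geq\frac d2b_{j-1}+1$, so they are positive. It follows that $a_j\geq(d/2)^{j-1}\geq2^{j-1}$.

Let $G_j=G\cap(1+I^j)$, an open normal subgroup. The image of $G/G_j$ spans $\Lambda/I^j$, so $|G/G_j|\geq2^{j-1}$. Since $x^{p^i}-1=(x-1)^{p^i}$ for $x\in G$, the exponent of $G/G_j$ divides the least power of $p$ that is at least $j$. It is therefore at most $pj$. For $j=\lceil\log_2m\rceil+1$, the finite $p$-group $G/G_j$ has order at least $m$, so it has a quotient of order exactly $m$.\end{proof}

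\subsection{Martinet's field} The next lemma contains Theorem~\ref{thm:martinet}. It also shows that $\sqrt{-1}$ can be adjoined without changing the root discriminant.

\begin{lemma}\label{lem:martinet}The fields $F_0=\bQ(\sqrt2,\sqrt{29},\sqrt{2415})$ and $F_0(\sqrt{-1})$ both have root discriminant $\beta$. The Galois group $G$ of the maximal unramified pro-$2$ extension of $F_0$ satisfies $d(G)\geq8$ and $r(G)\leq d(G)^2/4$.\end{lemma}

\begin{proof}We have $2415=3\cdot5\cdot7\cdot23\equiv3\bmod4$ and $70035=29\cdot2415$. Among the eight Dirichlet characters belonging to $F_0$, the $2$-part of the conductor is $1$ twice, $4$ twice, and $8$ four times. Each odd ramified prime divides four of the conductors. The conductor-discriminant formula gives $\rd(F_0)=4\sqrt{70035}$. The extension $F_0(\sqrt{-1})=F_0(\sqrt{-2415})$ of $F_0$ is unramified at odd primes by the first description and at $2$ by the second. So it has the same root discriminant.

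Let $k=\bQ(\sqrt2,\sqrt{29})$. The numbers of primes of $k$ above $2$, $3$, $5$, $7$, and $23$ are $1$, $2$, $2$, $4$, and $4$. All thirteen of these primes ramify in $F_0/k$. Let $L$ be the largest abelian extension of $k$ that is unramified over $F_0$. By class field theory, $\Gal(L/k)$ contains the quotient of a product of thirteen inertia groups of order $2$ by the image of $\cO_k^*$. Since $\rk_2\cO_k^*=4$, the group $\Gal(L/k)$ has $2$-rank at least $9$. Its subgroup $\Gal(L/F_0)$ of index $2$ therefore has $2$-rank at least $8$. So $d(G)\geq8$, and (\ref{eq:sha}) gives $r(G)\leq d(G)+8\leq d(G)^2/4$.\end{proof}

\subsection{A central Frobenius element} We use Labute's criterion \cite{Lab} in the form given by Schmidt \cite[Theorem 5.5]{Schm}. Let $p$ be odd, and let $Q$ be a finitely generated pro-$p$ group with $H^2(Q,\bF_p)\neq0$. If $H^1(Q,\bF_p)=U\oplus V$, where the cup product vanishes on $V\otimes V$ and maps $U\otimes V$ onto $H^2(Q,\bF_p)$, then $Q$ has cohomological dimension $2$.

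\begin{lemma}\label{lem:central}There are a set $S$ of six primes congruent to $1\bmod3$ and a prime $q\notin S$ with the following properties. Let $G$ be the Galois group of the maximal pro-$3$ extension of $\bQ$ unramified outside $S$. Let $g\in G$ be a Frobenius element at $q$, and let $N$ be the closed normal subgroup it generates. Then $d(G/N)=6$ and $r(G/N)=7$, and there is a continuous homomorphism $\kappa:N\to\bZ_3$ that sends every conjugate of $g$ to $1$.\end{lemma}

\begin{proof}By the Chebotarev density theorem, the cubic residue relations among a finite set of primes congruent to $1\bmod3$ can be prescribed arbitrarily \cite[Section 6]{Lab}. Choose $S=\{p_1,\dots,p_6\}$, with indices taken modulo $6$, so that for $j\neq i$ the prime $p_i$ is a noncube modulo $p_j$ exactly when $j=i+1$.

Let $\Phi$ be the free pro-$3$ group on $x_1,\dots,x_6$, and let $\Phi'$ be the open subgroup $\Phi^3[\Phi,[\Phi,\Phi]]$. By Koch's presentation \cite[Chapter 11]{Koch}, $G$ is the quotient of $\Phi$ by six relations $\rho_i=x_i^{p_i-1}[x_i^{-1},y_i^{-1}]$. Here, for $j\neq i$, the generator $x_j$ occurs in $y_i$ modulo the Frattini subgroup exactly when $p_i$ is a noncube modulo $p_j$. Thus
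$$\rho_i\equiv[x_i,x_{i+1}]^{\pm1}\bmod\Phi'\qquad(1\leq i\leq6).$$
Using Chebotarev's theorem again, choose $q$ so that a Frobenius element $g$ lifts to some $\rho_7\in\Phi$ with $\rho_7\equiv[x_1,x_4]\bmod\Phi'$. Then $Q=G/N$ equals $\Phi/R$, where $R$ is the closed normal subgroup generated by $\rho_1,\dots,\rho_7$.

The seven commutators above are linearly independent in the commutator subgroup of $\Phi/\Phi'$. So $d(Q)=6$ and $r(Q)=7$. Let $\chi_1,\dots,\chi_6\in H^1(Q,\bF_3)$ be dual to the generators. Up to sign, the value of $\chi_i\cup\chi_j$ on a relation is the exponent of $[x_i,x_j]$ in that relation modulo $\Phi'$. Each of our seven commutators involves one odd and one even index. The criterion above therefore applies with $U=\langle\chi_1,\chi_3,\chi_5\rangle$ and $V=\langle\chi_2,\chi_4,\chi_6\rangle$, and $Q$ has cohomological dimension $2$.

In particular $H_3(Q,\bF_3)=0$, so $H_2(Q,\bZ_3)$ is torsion-free. Hopf's exact sequence
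$$0\longrightarrow H_2(Q,\bZ_3)\longrightarrow R/[R,\Phi]\longrightarrow\Phi/[\Phi,\Phi]$$
now shows that $R/[R,\Phi]$ is torsion-free. It is minimally generated by $\rho_1,\dots,\rho_7$, so it is free over $\bZ_3$ on these elements. The coefficient of $\rho_7$ is a conjugation-invariant homomorphism $R\to\bZ_3$ that vanishes on $\rho_1,\dots,\rho_6$. It descends to the required homomorphism $\kappa$ on $N$.\end{proof}

\end{document}
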